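# Explicit Λ(p) sets of optimal size

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p>2$, a set of integers is a $\Lambda(p)$ set if the $L^p$ and $L^2$ norms are comparable on the trigonometric polynomials with frequencies in the set. Such a set has $O(N^{2/p})$ elements in $\{1,\dots,N\}$. Algebraic constructions attain this size when $p$ is an even integer, and Bourgain proved that a random set attains it for every $p$. No explicit example was known for the remaining exponents. For every real $p>2$, we give a deterministic algorithm that runs in time polynomial in $N$ and outputs $\lceil N^{2/p}\rceil$ elements of $\{1,\dots,N\}$ whose $\Lambda(p)$ constant depends only on $p$. The algorithm finds a set of residues modulo about $\log N$ by exhaustive search, and enlarges it by a bounded number of amplification steps.

## 1 Introduction

A random subspace of $L^p$ of suitable dimension is nearly Euclidean, but specific subspaces with this property are hard to exhibit. The oldest form of the question asks for a subspace spanned by characters. We write $e(x)=\exp(2\pi ix)$.

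**Definition 1.** For $p>2$ and $S\subset\mathbb Z$, let $\Lambda_p(S)$ be the least constant such that
$$\Big\|\sum_{s\in S}x_s\,e(sz)\Big\|_{L^p[0,1]}\le \Lambda_p(S)\Big(\sum_{s\in S}|x_s|^2\Big)^{1/2}$$
for all finitely supported complex coefficients. We call $S$ a $\Lambda(p)$ set if $\Lambda_p(S)<\infty$.

Taking all coefficients equal shows that a set $S\subset\{1,\dots,N\}$ has $O(\Lambda_p(S)^2N^{2/p})$ elements. We want a set of this size with $\Lambda_p(S)$ bounded independently of $N$. We call a construction *explicit* if it is deterministic and takes time polynomial in $N$, or equivalently in the size of the output. Logarithms are to base 2.

### 1.1 Previous work

Rudin [12] introduced $\Lambda(p)$ sets and proved the size bound. For even $p$ he constructed $\Lambda(p)$ sets that are not $\Lambda(q)$ for any $q>p$. In that case the norm counts solutions of an additive equation, and the sets of Bose and Chowla [1] have optimal size and bounded constant.

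The other exponents remained open until Bourgain [2] showed that a random set of size $N^{2/p}$ has bounded constant; see [8] for an exposition. Talagrand [15] and, recently, Burstein, Iosevich and Krause [4] gave different proofs. All three proofs are probabilistic, and none gives an efficient test that a sampled set is good. The lack of explicit examples for non-even $p$ is noted, for instance, in [13].

We know of two deterministic approaches for such $p$, and both lose an unbounded factor. For $p=2+4/d$, the decoupling theorem of Bourgain and Demeter [3] gives sets of optimal size, built from the paraboloid, with constant $N^{o(1)}$. For general $p$, one can take the integers whose digits lie in a small $\Lambda(p)$ set, as in the Cantor sets of Łaba and Wang [9]. This loses a constant factor per digit. In polynomial time one can search for a digit set in base about $\log N$, which gives the constant $N^{O(1/\log\log N)}$.

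The related problem of explicit Euclidean subspaces of $\ell_1$, not necessarily spanned by characters, has been approached through extractors and codes [6, 7].

### 1.2 Our contribution

We solve the explicit problem for all exponents. For every fixed real $p>2$, we construct deterministically, in time $N^{O_p(1)}$, a set $S\subset\{1,\dots,N\}$ with
$$|S|=\lceil N^{2/p}\rceil\qquad\text{and}\qquad\Lambda_p(S)=O_p(1).$$
This is Theorem 16. It also gives an explicit infinite $\Lambda(p)$ set of maximal density, which is not $\Lambda(q)$ for any $q>p$.

| Construction | Exponents | $\Lambda_p(S)$ | Type |
|---|---|---|---|
| Additive [1, 12] | even $p$ | $O(1)$ | deterministic |
| Random selection [2, 15, 4] | all $p>2$ | $O(1)$ | randomized |
| Paraboloid [3] | $p=2+4/d$ | $N^{o(1)}$ | deterministic |
| Digit sets, as in [9] | all $p>2$ | $N^{O(1/\log\log N)}$ | deterministic |
| Theorem 16 | all $p>2$ | $O(1)$ | deterministic |

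*Table 1: Polynomial-time constructions of subsets of $\{1,\dots,N\}$ of size $\Theta(N^{2/p})$.*

We bound the share of the $L^2$ mass of a polynomial that can lie on a test set $E$. The bound that we maintain is stronger than the $\Lambda(p)$ property by a power when $E$ is neither tiny nor dense. Our sets are trees of digits, and two features remove the loss per digit.

First, each digit selects a multiplier that is used to read the next digit. A test set is spread out by most multipliers, and few branches of the tree can keep selecting the exceptional ones. This handles dense test sets with a loss independent of the depth. The step borrows the use of one block as the seed for another from extractors [10], together with list recovery [5] and tree codes [14].

Second, each node keeps only a pseudorandom part of its children. A test set that is concentrated along a run of digits is then penalized by the digits that follow the run, through a Stein–Tomas type estimate [16]. This gain pays for the discarded children, so the exponent $2/p$ is reached exactly. Random translations, which also appear in [9], supply the Fourier decay needed for tiny test sets.

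Section 2 introduces the invariant and its basic properties. Section 3 proves the amplification theorem, and Section 4 iterates it. Section 5 lists open questions.

## 2 Good sets

In this section we define the property preserved by our construction and find small sets that have it. All moduli are powers of two. We equip $G_N=\frac1N\mathbb Z/\mathbb Z$ with the uniform probability measure. For $S\subset\mathbb Z_N$, an *$S$-polynomial* is a function $f(z)=\sum_{s\in S}x_se(sz)$ on $G_N$. For such sets, $\Lambda_p(S)$ refers to norms on $G_N$.

We define the density $\rho$, the *exponent* $\tau$, the kernel and the bias of $S$ by
$$\rho(S)=\frac{|S|}N=N^{-\tau(S)},\qquad \hat S(y)=\frac1{|S|}\sum_{s\in S}e(sy),\qquad \operatorname{bias}(S)=\max_{y\ne0}|\hat S(y)|.$$
For a weight $\varphi\ge0$ on $G_N$, let
$$\mu_S(\varphi)=\sup\big\{\mathbb E[\varphi|f|^2]: f\text{ an $S$-polynomial},\ \|f\|_2=1\big\}.$$
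This is the norm of $\sqrt\varphi\,P_S\sqrt\varphi$, where $P_S$ is the orthogonal projection onto the $S$-polynomials. Hence it is monotone and subadditive in each of $S$ and $\varphi$, and it is unchanged when either is translated.

For a set $E\subset G_N$ of density $\beta=|E|/N$, we write $\mu_S(E)=\mu_S(1_E)$. Then
$$\mu_S(E)=\rho(S)\,\Gamma_S(E),\qquad \mu_S(E)\le\Lambda_p(S)^2\beta^{1-2/p},\tag{1}$$
where $\Gamma_S(E)$ is the norm of the matrix $(\hat S(y-y'))_{y,y'\in E}$. The inequality is Hölder's. We often use that an $E\times E$ matrix with entries bounded by $a$ has norm at most $a|E|$.

**Definition 2.** Let $K\ge1$ and $c>0$. A set $S\subset\mathbb Z_N$ with exponent $\tau\in[2c,1-2c]$ is *$(K,c)$-good* if every nonempty $E\subset G_N$, of density $\beta$, satisfies
$$\mu_S(E)\le K\big(\beta^{\tau+c}+\rho(S)|E|^{\tau-c}\big)=K\beta^\tau\big(\beta^c+|E|^{-c}\big).$$

The right-hand side equals $\Psi_S(\beta):=K(\beta^{\tau+c}+N^{-c}\beta^{\tau-c})$, which is increasing and concave. Integrating over level sets and using Jensen's inequality gives $\mu_S(\varphi)\le\Psi_S(\mathbb E\varphi)$ whenever $0\le\varphi\le1$.

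### 2.1 Basic inequalities

A good set is a $\Lambda(p)$ set of optimal size. Above the critical exponent, small bias gives a nearly sharp constant.

**Lemma 3.** Let $S\subset\mathbb Z_N$ be $(K,c)$-good with exponent $\tau$. There is $C=C(K,c)$ such that:

(a) if $1-2/p=\tau$, then $\Lambda_p(S)\le C$;

(b) if $1-2/p=\nu\in(\tau,1)$, then $\Lambda_p(S)^2\le N^{\nu-\tau}\big(1+C\operatorname{bias}(S)^{\nu-\tau}\big)$.

*Proof.* (a) Let $\|f\|_2=1$, and let $a_j$ be the $j$th largest value of $|f|^2$. Then $a_jj/N\le\Psi_S(j/N)$, so $a_j^{p/2}\le C(N/j)\big((j/N)^c+j^{-c}\big)$. The average over $j\le N$ is bounded.

(b) For any $p$ with $1-2/p=\nu$, the quantity $\Lambda_p(S)^2=\|P_S\|_{L^{p'}\to L^p}$ equals $N^{\nu-\tau}$ times the $\ell^{p'}\to\ell^p$ norm of convolution with $\hat S$, for counting measure. Write $\hat S=1_{\{0\}}+D$. The first term has norm 1. Convolution with $D$ has bounded norm at $\nu=\tau$ by (a), and norm $\operatorname{bias}(S)$ at $\nu=1$. The Riesz–Thorin theorem gives the claim. ∎

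Next we split a frequency into its low and high digits. Let $M\mid N$. For $v\in S\bmod M$, the *fiber* $S_v\subset\mathbb Z_{N/M}$ is $\{(s-v)/M: s\in S,\ s\equiv v \pmod M\}$, defined up to translation. The *sections* of $E\subset G_N$ along $G_M$ are the sets $(E-z)\cap G_M$. Multiplication by $M$ maps $E$ to a set $ME\subset G_{N/M}$.

**Lemma 4.** Given $\varphi\ge0$, define $\psi$ on $G_{N/M}$ by $\psi(Mz)=\mu_{S\bmod M}\big(\varphi(z+\cdot)|_{G_M}\big)$. Then $\mu_S(\varphi)\le\max_v\mu_{S_v}(\psi)$. In particular,
$$\mu_S(E)\le\max_F\mu_{S\bmod M}(F)\cdot\max_v\mu_{S_v}(ME),$$
where $F$ ranges over the sections of $E$ along $G_M$. Moreover, $\Lambda_p(S)\le\Lambda_p(S\bmod M)\max_v\Lambda_p(S_v)$.

*Proof.* Write $f(z)=\sum_ve(vz)f_v(Mz)$, where $f_v$ is an $S_v$-polynomial. For fixed $z$, the function $f(z+\cdot)$ on $G_M$ is an $(S\bmod M)$-polynomial of squared norm $\sum_v|f_v(Mz)|^2$. Hence $\mathbb E[\varphi|f|^2]\le\sum_v\mathbb E[\psi|f_v|^2]$. Likewise $\|f\|_p^2\le\Lambda_p(S\bmod M)^2\,\big\|\sum_v|f_v|^2\big\|_{p/2}$, and the triangle inequality finishes the proof. ∎

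Goodness survives a mild thinning, or a lift to a slightly larger modulus, provided that the kernel hardly changes.

**Lemma 5.** Let $T\subset\mathbb Z_B$ be $(K,c)$-good, let $B\mid N$, and let $0<\zeta\le1/2$. Suppose that reduction modulo $B$ maps $S\subset\mathbb Z_N$ injectively into $T$, and that
$$\rho(S)\ge B^{-c\zeta/8}\rho(T),\qquad |\hat S-\hat T|\le B^{-\zeta}\ \text{ on }G_N,$$
where $\hat T$ is extended by zero outside $G_B$. Then $S$ is $(3K,c/2)$-good.

*Proof.* Put $\tau=\tau(T)$. The hypotheses give $N\le B^{1+c/16}$ and $|\tau(S)-\tau|\le c/16$.

Suppose $|E|\le B^\zeta$. The matrix $(\hat T(y-y'))_{y,y'\in E}$ is block diagonal, with one block for each coset of $G_B$. Since $|E|\le\sqrt B$, each block has norm at most $2K|E|^{\tau-c}$. Thus $\Gamma_S(E)\le2K|E|^{\tau-c}+1$, which suffices.

Suppose $|E|>B^\zeta$. The fibers of $S$ over $T$ are single points, so Lemma 4 and concavity give $\mu_S(E)\le\Psi_T(\beta)$. It remains to note that
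$$\rho(T)(\beta B)^{\tau-c}\le\rho(S)B^{c\zeta/8}|E|^{\tau-c}\le\rho(S)|E|^{\tau-7c/8}.\qquad∎$$

### 2.2 Small good sets

We need one result on random selection, which goes back to Talagrand [15]. The form below is [4, Lemma 2.1], applied to the characters of $G_B$ with its parameter $\lambda$ set to $\epsilon\ln B$.

**Theorem 6.** Let $q>2$ and $0<\epsilon<1$, let $B$ be sufficiently large, and let $T$ be a uniformly random subset of $\mathbb Z_B$ of a given size. With probability at least $1-1/(4B)$, every function $f$ on $G_B$ satisfies
$$\|P_Tf\|_2^2\le C_{q,\epsilon}\big(\|f\|_{q'}^2+\rho(T)B^\epsilon\|f\|_2^2\big),\qquad 1/q+1/q'=1.$$

**Lemma 7.** For every $c\in(0,1/4)$ there is $K$ with the following property. For all large $B$, and any prescribed size with exponent in $[2c,1-2c]$, one can find in time $2^{O(B)}$ a $(K,c)$-good set $T\subset\mathbb Z_B$ of that size with $\operatorname{bias}(T)\le B^{-c/2}$.

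*Proof.* Since $|T|\ge B^{2c}$, Hoeffding's inequality for sampling without replacement gives $\operatorname{bias}(T)\le B^{-c}\log B$ with probability $1-o(1)$. Then $\Gamma_T(E)\le2$ whenever $|E|\le B^{c/2}$.

For larger $E$, apply Theorem 6 with $q=2/c$ and $\epsilon=c^2/2$ to functions supported on $E$. By Hölder's inequality,
$$\mu_T(E)\le C\big(\beta^{1-c}+\rho(T)B^{c^2/2}\big)\le C\big(\beta^{\tau+c}+\rho(T)|E|^{\tau-c}\big).$$
So a suitable set exists. We find one by trying all $T$ and all $E$, doubling $K$ to allow for numerical error. ∎

## 3 Amplification

In this section we turn a good subset of $\mathbb Z_B$ into a good subset of $\mathbb Z_N$, where $N=B^k$. The new constants will not depend on $k$.

Fix $K_0,c_0$ and $\eta>0$, and let $T_0\subset\mathbb Z_B$ be $(K_0,c_0)$-good. We set
$$K=3K_0,\quad c=\frac{c_0}2,\quad \epsilon=\frac c{10},\quad \theta=\min\Big\{\frac\eta2,\frac{c^3}{100}\Big\},\quad \delta=\frac\theta{20},\quad g=\Big\lceil\frac1\delta\Big\rceil,\quad \gamma=\frac{\theta\epsilon^2}8,\quad c'=\frac{c\gamma}4 .$$
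Note that $c\le1/8$. Throughout the section, $k$ is sufficiently large and
$$\log k\le(\log B)^{1/3},\qquad k\cdot\operatorname{bias}(T_0)^{c'}\le\sqrt{\log B}.\tag{2}$$
Constants $C$ depend only on $K_0,c_0,\eta$. The notation $o(1)$ refers to $k\to\infty$, uniformly in $B$ and $T_0$. In particular, $n:=\log N$ equals $B^{o(1)}$.

We treat $Q=B^\epsilon$ and $R=B^\theta$ as powers of two. This changes $\epsilon$ and $\theta$ by $o(1)$, which the estimates below absorb.

### 3.1 The tree

We first divide the digits into classes that are determined by their residues modulo $Q$.

**Lemma 8.** In time $B^{O(1)}$ one can color $\mathbb Z_Q$ with $R$ colors and find sets $T^1,\dots,T^R\subset T_0$ of equal size $(1-o(1))|T_0|/R$, such that the residues of the elements of $T^a$ have color $a$. Each $T^a$, and also their union $T$, is $(K,c)$-good and has bias at most $\operatorname{bias}(T_0)+B^{-c\epsilon}$.

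*Proof.* Let $X$ be the part of $T_0$ in one residue class modulo $Q$. The polynomial $|X|^{-1/2}\sum_{u\in X}e(uz)$ has squared modulus $|X|$ on $G_Q$. Goodness gives $|X|Q/B\le2K_0(Q/B)^{\tau(T_0)}$, and so $|X|\le2K_0Q^{-4c}|T_0|$.

Color the residues independently and uniformly. By Hoeffding's inequality, with high probability, for every color and every $y$, the sum of $e(uy)$ over the elements of that color differs from $|T_0|\hat T_0(y)/R$ by $O(Q^{-2c}|T_0|\log B)$. This error is $o(B^{-c\epsilon}|T_0|/R)$. The method of conditional expectations [11] finds such a coloring.

Trim the classes to equal size. Their kernels, and that of their union, are then within $B^{-c\epsilon}$ of $\hat T_0$. Lemma 5 applies with $\zeta=c\epsilon$. ∎

From now on we write
$$\tau_0=\tau(T),\qquad \tau_1=\tau(T^a)=\tau_0+\theta,\qquad \sigma=1-\tau_1\ge2c,\qquad t=\lfloor\gamma k\rfloor .$$
A *node* of depth $i\le k$ is a word $(u_1,\dots,u_i)\in T^i$, whose letters we view as integers in $[0,B)$. We make the following independent uniform choices.

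- **Multipliers.** For each level $i\le k$ and each $u\in T$, choose $a_{i,u}\in\mathbb Z_N$ with $a_{i,u}\equiv1\pmod B$. On the levels $i\equiv1\pmod g$, put $a_{i,u}=1$ instead.
- **Children.** A node of depth less than $k-t$ chooses a class $T^a$. A node of depth at least $k-t$ chooses a single letter of $T$. Its children are its extensions by the chosen letters. This defines the descendants of every node.
- **Shifts.** Each $u_1\in T$ chooses $\operatorname{sh}(u_1)\in B\mathbb Z_N$.

The *address* $s(u_1,\dots,u_i)\in\mathbb Z_{B^i}$ is the unique lift $s$ of $s(u_1,\dots,u_{i-1})$ such that
$$\frac{a_{i,u_{i-1}}\,s}{B^i}\bmod1\ \in\ \Big[\frac{u_i}B,\frac{u_i+1}B\Big).\tag{3}$$
On the first level the multiplier is 1, so $s(u_1)=u_1$. Since all multipliers are $1$ modulo $B$, the new base-$B$ digit of the address is $u_i$ plus a constant that depends on the parent. This remains meaningful for any last letter $u_i\in\mathbb Z_B$.

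The *shifted address* of a node is its address plus $\operatorname{sh}(u_1)$, modulo $B^i$. Our set $S\subset\mathbb Z_N$ consists of the shifted addresses of the depth-$k$ descendants of the root. Its exponent is
$$\tau=\tau_1+\sigma t/k\in[\tau_1+c\gamma,\ \tau_1+\gamma].\tag{4}$$

We also need the corresponding sets for subtrees. Let $v$ have depth $i$, and let $1\le I<J\le k-i$.

- $S(v,J)\subset\mathbb Z_{B^J}$ is obtained from the shifted addresses of the descendants of $v$ at depth $i+J$ by deleting their $i$ common low digits. We use this notation for all $J\ge0$. Its reduction modulo $B^I$ is $S(v,I)$, and its fibers are the sets $S(w,J-I)$ for descendants $w$. The set $S(v,1)$ is a translate of a class, or a single point. If $i\ge1$, the shift only translates $S(v,J)$.
- $S(v,I,J)$ is defined in the same way, except that every node of depth at least $i+I$ takes all letters of $T$. Given the earlier levels, each of its elements lies in $S(v,J)$ with the same probability $\pi_{I,J}\le R^{-(J-I)}$.
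- $S'(v,I)\subset\mathbb Z_{B^IQ}$ is obtained by extending each descendant at depth $i+I$ by all letters of $\mathbb Z_B$ that have the color of its children, and reducing modulo $B^IQ$. It contains $S(v,I+1)\bmod B^IQ$.

Finally, put $L_0=\lceil(g+2)/\delta\rceil$. Consider a window of $L\ge L_0$ levels that starts at depth $i$. Call an index $j\le L$ *usable* if $j>\lceil\delta L\rceil+g$ and $i+j\not\equiv1\pmod g$. At most $3\delta L$ indices are not usable. We write
$$\alpha_{j,u}=\frac{a_{i+j,u}}{B^j},\qquad W(x)=\Big|\frac1B\sum_{0\le m<B}e(mx)\Big|^2 .$$

The next lemma lists everything we need from the random choices.

**Lemma 9.** For any fixed $\ell\ge2$, one can find deterministically, in time $N^{O(\ell)}$, choices with the following properties.

**(P1)** For all $v,I,J$, all $F\subset G_{B^J}$ and all $F'\subset G_{B^IQ}$,
$$\mu_{S(v,J)}(F)\le\pi_{I,J}\,\mu_{S(v,I,J)}(F)+n|F|B^{-(\tau_1+c)I},$$
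$$\mu_{S'(v,I)}(F')\le R^{-1}\max_{F''}\mu_{S(v,I)}(F'')+n|F'|B^{-(\tau_1+c)I},$$
where $F''$ ranges over the sections of $F'$ along $G_{B^I}$.

**(P2)** $|\hat S(y)|\le B^{-c/2}$ for all $y\notin G_B$.

**(P3)** For every window of length $L\ge L_0$, and every $b\in\mathbb Z_{B^L}$ not divisible by $B^{\lceil\delta L\rceil}$,
$$\sum_{j\text{ usable}}\ \sum_{u\in T}W(\alpha_{j,u}b)\le3L/c .$$

**(P4)** Let $v$ have depth $i$, let $L_0\le L\le k-i$, and let $\mathcal L\subset\{1,\dots,L\}\times T$ have at most $\ell L$ elements. Say that $u\in T^L$ *fits* $\mathcal L$ if $(j,u_j)\in\mathcal L$ for all but at most $4\delta L$ indices $j$. Then the fitting words $u$ for which $vu$ descends from $v$ have at most $8\ell k/(\theta L)$ distinct prefixes of length $\lceil\delta L\rceil$.

*Proof.* We first show that each property fails with probability $o(1)$.

(P1) Condition on the multipliers, the shifts, and the choices at depths less than $i+I$. For each $y$, the sum
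$$\sum_s\big(1_{S(v,J)}-\pi_{I,J}1_{S(v,I,J)}\big)(s)\,e(sy)$$
splits into at most $B^{\sigma I}$ independent centered terms, one for each descendant at depth $i+I$. Each term has modulus at most $B^{J-I}$. By Hoeffding's inequality, the sum is at most $nB^{\sigma I/2+J-I}$ except with probability $\exp(-\Omega(n^2))$. There are $N^{O(1)}$ such sums. After division by $B^J$, the matrices of $P_{S(v,J)}$ and $\pi_{I,J}P_{S(v,I,J)}$ differ entrywise by at most $nB^{\sigma I/2-I}\le nB^{-(\tau_1+c)I}$. This gives the first inequality.

For the second, the conditional mean of $1_{S'(v,I)}$ is $R^{-1}$ times the indicator of the full preimage of $S(v,I)$ in $\mathbb Z_{B^IQ}$. The projection for this preimage acts as $P_{S(v,I)}$ on each coset of $G_{B^I}$. The same argument applies, with $Q$ in place of $B^{J-I}$.

(P2) Condition on everything except the shifts. For $y\notin G_B$, the value $\hat S(y)$ is an average of $B^\sigma$ independent centered terms of modulus at most 1. It is therefore at most $nB^{-\sigma/2}\le B^{-c/2}$, except with probability $\exp(-\Omega(n^2))$.

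For the other two properties we use that a sum $X$ of independent $[0,1]$-valued variables satisfies
$$\Pr[X\ge x]\le z^{-x}\,\mathbb E z^X\le z^{-x}\exp(z\,\mathbb EX)\qquad(z\ge1).\tag{5}$$

(P3) Write $a_{i+j,u}=1+Ba'$. Then $\alpha_{j,u}b=b/B^j+a'b/B^{j-1}$. For usable $j$, the element $b/B^{j-1}$ has order greater than $B$ in $\mathbb R/\mathbb Z$. As $W$ is a trigonometric polynomial of degree less than $B$ with constant term $1/B$, each summand has mean $1/B$. The sum has mean at most $LB^{-2c}$. By (5) with $z=B^c$, it exceeds $3L/c$ with probability at most $B^{-2L}$. A union bound over $i$, $L$ and $b$ finishes this case.

(P4) Put $I=\lceil\delta L\rceil$. The number of fitting words is at most $2^LB^{4\delta L}2^{\ell L}\le B^{5\delta L}$. For $w\in T^I$, let $X_w$ indicate that some fitting word $u$ has prefix $w$ and that $vu$ descends from $vw$. These variables are independent. Their sum has mean at most $B^{5\delta L}R^{-(L-I)}\le B^{-\theta L/2}$. By (5) with $z=B^{\theta L/2}$, the sum exceeds $8\ell k/(\theta L)$ with probability $O(N^{-4\ell})$. There are at most $N^{3\ell}$ triples $(v,L,\mathcal L)$.

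We now derandomize. Each tail bound above is Markov's inequality for an exponential moment, with real and imaginary parts treated separately. We add these $N^{O(\ell)}$ normalized exponentials, and fix the choices one at a time so that the conditional expectation of the sum stays below 1. We fix the multipliers first, using only (P3), where the expectation factorizes. The other bounds hold for any fixed multipliers.

For (P1) and (P2), each exponential is a product over the descendants of a node, and each factor depends only on that descendant and its shift. Its conditional expectation is computed from the leaves upward: multiply over children, and average over the choices not yet fixed. For (P4), the expectation is a product over $w$, and $\Pr[X_w=1]$ is computed by a similar recursion. There are $N^{O(1)}$ choices, each with at most $N$ values, and $N^{O(1)}$ bits of precision suffice. ∎

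We fix such choices. The constant $\ell$ is specified in the proof of Lemma 11, and depends only on $K_0,c_0,\eta$.

### 3.2 Dense test sets

In this subsection we prove a bound that does not lose a constant factor at every level. Let $\Psi=\Psi_T$, and put
$$\Phi(\beta)=\beta^{\tau_0+c/2}+B^{-c}\beta^{(\tau_0-c)/2}.$$
Observe that
$$\Phi(\beta)\le2\beta^{\tau_0+c/2}\qquad\text{for }B^{-c}\le\beta\le1.\tag{6}$$
For a set $U$ of frequencies, let $\kappa(U)$ be the least constant such that $\mu_U(\varphi)\le\kappa(U)\Phi(\mathbb E\varphi)$ for all $0\le\varphi\le1$. It is at most $|U|$, since $\Phi(\beta)\ge\beta$.

For $0<h\le1$ we have $\Psi(h)\,\Phi(\min\{1,2\beta/h\})\le Ch^{c/2}\Phi(\beta)$. For the first term of $\Psi$, this follows from $\Phi(2\beta/h)\le2h^{-\tau_0-c/2}\Phi(\beta)$. For the second, it follows from $\Phi(x)\le2x^{(\tau_0-c)/2}$ on $[0,1]$ and $\tau_0-c\ge c$.

Now let $0\le\psi\le1$ have mean $\beta$. The set $\{h/2<\psi\le h\}$ has density at most $2\beta/h$. Summing over $h=\omega,\omega/2,\dots$ gives
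$$\mu_U\big(\Psi(\psi)\,1_{\{\psi\le\omega\}}\big)\le C\omega^{c/2}\kappa(U)\,\Phi(\beta)\qquad(0<\omega\le1).\tag{7}$$
Combining Lemma 4 with the case $\omega=1$, applied to the averages of $\varphi$ over cosets of $G_B$, we obtain
$$\kappa(S(v,L))\le C\max_{w\text{ child of }v}\kappa(S(w,L-1)).\tag{8}$$

Iterating (8) would lose $C^L$. The next lemma lets us separate frequencies by a letter deep in the tree, without first separating them by all the earlier letters. Write
$$A_\alpha\varphi(z)=\frac1B\sum_{0\le m<B}\varphi(z+m\alpha).$$

**Lemma 10.** Let $V\subset U\subset\mathbb Z_M$, $\alpha\in G_M$ and $\xi\in\mathbb R$. Suppose that $V$ is the union of the sets
$$V_u=\{s\in V:\ \alpha s+\xi\bmod1\in[u/B,(u+1)/B)\},\qquad u\in T.$$
Then for every $0\le\varphi\le1$ of mean $\beta$, and every $0<\omega\le1$,
$$\mu_V(\varphi)\le\frac C\omega\max_u\mu_{V_u}(A_\alpha\varphi)+C\omega^{c/2}\kappa(U)\Phi(\beta).$$

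*Proof.* For $s\in V_u$, write $\alpha s+\xi\equiv(u+\vartheta_s)/B$ with $0\le\vartheta_s<1$. Given $f=\sum_{s\in V}x_se(sz)$, put $f_{u,l}=\sum_{s\in V_u}\vartheta_s^lx_se(sz)$. Then $\sum_u\|f_{u,l}\|_2^2\le\|f\|_2^2$ for every $l\ge0$. Expand $e(\vartheta_sm/B)$ in a power series and apply Cauchy–Schwarz. For $0\le m<B$ this gives
$$|f(z+m\alpha)|^2\le\exp(2\pi)\sum_{l\ge0}\frac{(2\pi)^l}{l!}\Big|\sum_{u\in T}f_{u,l}(z)\,e(um/B)\Big|^2 .$$
The inner sum is a $T$-polynomial in $m/B\in G_B$. Multiply by $\varphi(z+m\alpha)$, average over $m$ using the goodness of $T$, and then average over $z$. We get
$$\mu_V(\varphi)\le\exp(4\pi)\max_u\mu_{V_u}\big(\Psi(A_\alpha\varphi)\big).$$
Where $A_\alpha\varphi>\omega$, use $\Psi(A_\alpha\varphi)\le(2K/\omega)A_\alpha\varphi$. Elsewhere, use (7). ∎

We can now remove a constant fraction of the levels at once.

**Lemma 11.** Let $v$ have depth $i\ge1$, let $L_0\le L\le k-i$, and put $I=\lceil\delta L\rceil$. Then
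$$\kappa(S(v,L))\le C\,\frac kL\,\max_w\kappa(S(w,L-I)),$$
where $w$ ranges over the descendants of $v$ at depth $i+I$.

*Proof.* Write $U=S(v,L)$ and $\kappa=\kappa(U)$, and let $\kappa'$ be the maximum on the right. Each $s\in U$ corresponds to a word $(u_1,\dots,u_L)$ below $v$.

Fix $0\le\varphi\le1$ of mean $\beta>0$. Let $\varphi_0$ be its average over the cosets of $G_{B^I}$, and let $\varphi_1=\varphi-\varphi_0$. No frequency of $\varphi_1$ is divisible by $B^I$, and $\|\varphi_1\|_2^2\le\beta$. By Parseval's identity and (P3),
$$\sum_{j\text{ usable}}\sum_{u\in T}\|A_{\alpha_{j,u}}\varphi_1\|_2^2\le3L\beta/c .$$
For a small constant $\omega_0$, chosen below, define
$$\mathcal L=\big\{(j-1,u):\ j\text{ usable},\ \|A_{\alpha_{j,u}}\varphi_1\|_2^2>\omega_0\beta\big\}.$$
Then $|\mathcal L|\le\ell L$, where $\ell=\lceil3/(c\omega_0)\rceil$. For usable $j$, let $V^j$ be the set of $s\in U$ with $(j-1,u_{j-1})\notin\mathcal L$.

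*A bound for $V^j$.* Let $j_0\in(j-g,j)$ satisfy $i+j_0\equiv1\pmod g$. The multiplier on that level is the same for all words. So (3) allows us to apply Lemma 10 and fix the letter $u_{j_0}$. This fixes the next multiplier, and we apply the lemma again. We continue in this way through level $j$.

There are at most $g$ applications. In each we choose $\omega$ small in terms of the earlier choices. We obtain a constant $C_1$, independent of $\omega_0$, such that
$$\mu_{V^j}(\varphi)\le C_1\max\mu_U(A'A_{\alpha_{j,u}}\varphi)+\frac\delta4\kappa\Phi(\beta).$$
The maximum is over $u$ with $(j-1,u)\notin\mathcal L$, and over products $A'$ of averaging operators.

The weight $A'A_{\alpha_{j,u}}\varphi_0$ is invariant under $G_{B^I}$, takes values in $[0,1]$, and has mean $\beta$. By Lemma 4, it contributes at most $\kappa'\Phi(\beta)$.

The weight $\psi=|A'A_{\alpha_{j,u}}\varphi_1|$ satisfies $\psi\le1$, $\mathbb E\psi\le2\beta$ and $\mathbb E\psi^2\le\omega_0\beta$. So $\{\psi>h\}$ has density at most $\beta r(h)$, where $r(h)=\min\{2/h,\ \omega_0/h^2\}$. Both exponents in $\Phi$ lie in $[c/2,1-c]$, and hence
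$$\mu_U(\psi)\le\kappa\Phi(\beta)\int_0^1\big(r(h)^{c/2}+r(h)^{1-c}\big)\,dh .$$
By dominated convergence, the integral tends to 0 with $\omega_0$. Choose $\omega_0$ so that it is at most $\delta/(4C_1)$. Then
$$\mu_{V^j}(\varphi)\le\big(C_1\kappa'+\delta\kappa/2\big)\Phi(\beta).\tag{9}$$

*Words that do not fit $\mathcal L$.* Each such word lies in at least $\delta L$ of the sets $V^j$. Given a polynomial $f$ supported on these words, divide each coefficient equally among the sets $V^j$ that contain it. This writes $f=\sum_jf_j$, where $f_j$ is a $V^j$-polynomial and $\sum_j\|f_j\|_2^2\le\|f\|_2^2/(\delta L)$. Since $|f|^2\le L\sum_j|f_j|^2$, these words contribute at most $1/\delta$ times the bound (9).

*Words that fit $\mathcal L$.* By (P4), they lie in at most $Ck/L$ residue classes modulo $B^I$. By Lemma 4, each class contributes at most $\kappa'\Phi(\beta)$.

Taking the supremum over $\varphi$ gives $\kappa\le(C_1/\delta+Ck/L)\kappa'+\kappa/2$. Since $\kappa$ is finite, the lemma follows. ∎

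**Corollary 12.** We have $\kappa(S)\le C$, and $\kappa(S(v,L))\le B^{o(1)}$ for all $v$ and $L$.

*Proof.* We use (8) at the root and for lengths below $L_0$, and Lemma 11 otherwise. Each use of the lemma shrinks the length by a factor of at least $1/(1-\delta)$. In general this gives the bound $(Ck)^{O(\log k)}$, which is $B^{o(1)}$ by (2).

For $S$ itself, we stop once the remaining length is at most $t$, because the remaining fibers are then single points. This takes $O(1)$ steps, and $k/L=O(1)$ in each of them. ∎

### 3.3 Sparse test sets

By (6), Corollary 12 is strong down to density $B^{-c}$. For sparser sets we cut the levels into pieces, according to where the test set loses its density. Put $\lambda=\tau_1+2\gamma$. By (4) we have $\lambda\ge\tau+\gamma$, and also $\lambda\le\tau_0+c/4$.

**Lemma 13.** Every $E\subset G_N$ of density $\beta$ satisfies
$$\mu_S(E)\le B^{o(1)}\beta^\lambda+N^{o(1)}\rho(S)|E|^{\tau_1}.$$

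*Proof.* For $z\in E$ and $0\le j\le k$, let $B^{-d_j}$ be the least power of two that is at least the density of $E$ in $z+G_{B^j}$. Then
$$d_0=0,\qquad d_{j+1}\le d_j+1,\qquad B^{-d_k}\le2\beta.$$
The sequence $(d_j)$ need not be monotone. For a piece that starts at depth $i$, write $x(j)=d_{i+j}-d_i$, so that $x(j)\le j$.

*Cutting the levels.* We proceed in rounds, starting at depth 0. A round first takes a *light* piece, whose length is the largest $J\ge0$ such that $x(j)\le c$ for all $j\le J$. If this piece reaches depth $k$, or if $x(J)\ge c/2$, the round ends.

Otherwise the round also takes a *heavy* piece, which starts where the light piece ends and therefore has $x(1)>c/2$. Its length $J$ is the least $j\ge1$ with $x(j)\le(1-\epsilon)j$. If there is no such $j$, the piece runs to depth $k$ and is called *unfinished*.

Each heavy piece has a middle cut $I<J$, specified below. We put $\Delta=x(J)-x(I)$. We always have $x(I)\ge(1-\epsilon)I$, and finished pieces satisfy $\Delta\le(1-\epsilon)(J-I)$.

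The *record* of $z$ lists the types of its pieces, their endpoints and middle cuts, and the values $d_j$ at those depths. There are at most $(Ckn)^{3m}=B^{o(m)}$ records with $m$ rounds. Fix a record, and let $E'$ be the set of points that have it.

Let $i<j$ be recorded depths. A coset of $G_{B^j}$ that meets $E'$ contains at most $B^{j-d_j}$ points of $E$. A coset of $G_{B^i}$ that meets $E'$ contains at least $B^{i-d_i}/2$ points of $E$. Therefore
$$\text{every section of }B^iE'\text{ along }G_{B^{j-i}}\text{ has density at most }2B^{-(d_j-d_i)}.\tag{10}$$

Say that a piece from depth $i$ to depth $i+J$ has *gain* $H$ if $\mu_{S(v,J)}(F)\le B^{-H}$ for all $v$ of depth $i$ and all sections $F$ of $B^iE'$ along $G_{B^J}$. By Lemma 4, $\mu_S(E')\le B^{-\sum H}$, where the sum is over the pieces.

*Light pieces.* If $0\le x(J)\le c$, then (6), (10) and Corollary 12 give gain $(\lambda+c/4)\,x(J)-o(1)$. If $x(J)<0$, we use the trivial gain 0.

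*Heavy pieces.* By Lemma 3(a), Lemma 4 and (1), every test set $F$ of density $\beta_F$ satisfies
$$\mu_{S(v,I)}(F)\le C^I\beta_F^{\tau_1}.\tag{11}$$
The same bound holds with exponent $\tau_0$ for a tree in which every node takes all of $T$. So Lemma 4 and (10) give $\mu_{S(v,I,J)}(F)\le C^JB^{-\tau_1x(J)+\theta\Delta}$ for the sections $F$ of the piece. Also $|F|\le2B^{\epsilon I+J-I}$. When $J-I\le2\epsilon J$, we insert these bounds in (P1) and use $c=10\epsilon$ to get
$$\mu_{S(v,J)}(F)\le B^{-\tau_1x(J)+o(J)}\big(\pi_{I,J}B^{\theta\Delta}+B^{-4\epsilon J}\big).\tag{12}$$
There are five cases.

(a) *Finished, $J\le2/\epsilon$, and $\Delta\ge\theta/2$ for $I=J-1$.* Here $\Delta\le1-\epsilon$. Apply (11) to the first $I$ levels. On the last level, the goodness of a class gives the factor $CB^{-\tau_1\Delta}(B^{-c\Delta}+B^{-c(1-\Delta)})$. The gain is $\tau_1x(J)+c\theta/2-o(1)$.

(b) *Finished, $J\le2/\epsilon$, and $\Delta<\theta/2$ for $I=J-1$.* Here $I\ge1$, since $x(1)>c/2$. The sections of $F$ along $G_{B^IQ}$ have at most $2QB^{\epsilon I}$ points. Lemma 4, the second part of (P1), and (11) give
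$$\mu_{S(v,J)}(F)\le C^IB^{-\theta-\tau_1x(I)}+2nB^{-\tau_1I-8\epsilon I}.$$
As $x(I)>x(J)-\theta/2$, the gain is $\tau_1x(J)+\theta/2-o(1)$.

(c) *Finished, and $J>2/\epsilon$.* Take $I=J-\lfloor\epsilon J\rfloor$. Then $\pi_{I,J}B^{\theta\Delta}\le B^{-\theta\epsilon(J-I)}$. By (12), the gain is $\tau_1x(J)+\theta\epsilon^2J/2-o(J)$.

(d) *Unfinished, and $t\ge2\epsilon J$.* Take $I=J-\min\{t,J\}$. Then $\Delta\ge(1-\epsilon)J-I\ge\epsilon J$. The fibers below the middle cut are single points, so they contribute the factor $2B^{-\Delta}$. With (11), the gain is $\tau_1x(J)+\sigma\epsilon J-o(J)$.

(e) *Unfinished, and $t<2\epsilon J$.* Take $I=J-t$. Then $\pi_{I,J}=B^{-(\sigma+\theta)t}$ and $\Delta\le t$. By (12), the gain is $\tau_1x(J)+\sigma t-o(k)$.

In cases (a) to (d), the gain is at least $\tau_1x(J)+3\gamma J$, which is at least $\lambda x(J)+\gamma$.

*Summation.* Let $a$ be either $\tau_1$ or $\lambda$. Every round except the last contains either a light piece with $x(J)\ge c/2$ or a heavy piece of type (a) to (d). Its total gain is therefore at least $a$ times its increment of $d$, plus $\gamma-o(1)$. The increments add up to $d_k$.

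Consequently, a record with $m$ rounds and no piece of type (e) has
$$\mu_S(E')\le B^{o(m)-\gamma(m-1)}\beta^\lambda .$$
A record that ends with a piece of type (e) has
$$\mu_S(E')\le B^{o(m)-\gamma(m-1)}N^{o(1)}B^{-\sigma t}\beta^{\tau_1}.$$
We sum over all records, which gives a geometric series in $m$. Since $B^{-\sigma t}\beta^{\tau_1}=\rho(S)|E|^{\tau_1}$, the lemma follows. ∎

### 3.4 Small test sets and the amplification theorem

The factor $N^{o(1)}$ in Lemma 13 is harmless unless $E$ has few points. That range is covered by Fourier decay.

**Lemma 14.** If $|E|\le N^{c/2}$, then $\Gamma_S(E)\le C|E|^{\tau-c'}$.

*Proof.* On $G_B$, the kernel $\hat S$ equals the kernel of the class chosen by the root. Outside $G_B$ it is bounded by (P2). For $|E|\le B^{c/2}$, splitting $E$ into cosets of $G_B$ therefore gives $\Gamma_S(E)\le2K|E|^{\tau_1}+1$. By (4), this suffices.

Now let $|E|>B^{c/2}$. Put $I=k-t$ and $S^+=S(\text{root},I,k)$. We have $\rho(S)=\pi_{I,k}\,\rho(S^+)=B^{-\tau_1I-t}$. Dividing (P1) by this density gives
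$$\Gamma_S(E)\le\Gamma_{S^+}(E)+n|E|B^{t-cI}\le\Gamma_{S^+}(E)+1 .$$
Let $\nu=\tau_1+c\gamma/2$, and let $b_*$ be the largest bias among $T,T^1,\dots,T^R$. Apply Lemma 3(b) on each level of $S^+$, multiply using Lemma 4, and use (1). We get
$$\Gamma_{S^+}(E)\le\big(1+Cb_*^{c\gamma/2}\big)^k|E|^\nu .$$
By Lemma 8 and (2), the first factor is $\exp(O(\sqrt{\log B}))$, which is at most $|E|^{c'}$. Finally, $\nu+c'\le\tau-c'$ by (4). ∎

The three ranges together give the main result of this section.

**Theorem 15.** For all $K_0,c_0,\eta$ there are $K'$, $k_0$ and $\theta,\gamma,c'\in(0,\eta)$ with the following property. Let $T_0\subset\mathbb Z_B$ be $(K_0,c_0)$-good, and let $k\ge k_0$ satisfy (2). Then one can compute deterministically, in time $B^{O(k)}$, a $(K',c')$-good set $S\subset\mathbb Z_{B^k}$ with
$$\operatorname{bias}(S)\le\operatorname{bias}(T_0)+B^{-c'},\qquad 1-\tau(S)=(1-\tau(T_0)-\theta)(1-\gamma)+o(1).$$

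*Proof.* The running time follows from Lemmas 8 and 9, the exponent from (4), and the bias from (P2) and Lemma 8. It remains to check Definition 2 for a set $E$ of density $\beta$.

- If $\beta\ge B^{-c}$, then Corollary 12 and (6) give $\mu_S(E)\le C\beta^\lambda\le C\beta^{\tau+c'}$.
- If $|E|\le N^{c/2}$, then Lemma 14 applies.
- Otherwise, $B^{o(1)}\beta^\lambda\le\beta^{\tau+c'}$ and $N^{o(1)}|E|^{\tau_1}\le|E|^{\tau-c'}$, so Lemma 13 applies. ∎

## 4 Λ(p) sets of integers

In this section we reach an arbitrary modulus with a bounded number of amplification steps, and then adjust the size. The number $m$ below is part of the input only so that the statement makes sense for every real $p$.

**Theorem 16.** For every real $p>2$ there are a constant $C_p$ and a deterministic algorithm with the following property. Given $N$ and $m=\lceil N^{2/p}\rceil$, the algorithm outputs, in time $N^{O_p(1)}$, a set $S\subset\{1,\dots,N\}$ with $|S|=m$ and $\Lambda_p(S)\le C_p$.

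*Proof.* We may assume that $N$ is large. Let $n=\lfloor\log N\rfloor$.

*Constants.* Put $c_0=\frac14\min\{2/p,\ 1-2/p\}$, and take $K_0$ from Lemma 7. For $j\ge1$, apply Theorem 15 to $(K_{j-1},c_{j-1})$ with $\eta=2^{-j-2}c_0$, and call the resulting constants $K_j,c_j,\theta_j,\gamma_j$. Set
$$a=\frac{c_1c_2}2,\qquad D=\Big\lceil\frac4a\Big\rceil,\qquad \xi=\frac{c_{D+2}}{32p}.$$
Let $F$ be the composition of the maps $x\mapsto(x-\theta_j)(1-\gamma_j)$, in the order $j=1,\dots,D+2$. It decreases each $x\in[c_0,1]$ by at most $c_0/2$. So there is a rational $x_0\in[2/p,\ 2/p+c_0]$ with
$$2/p+\xi/2<F(x_0)<2/p+\xi .$$
All these constants depend only on $p$.

*The initial set.* Let $B_0$ be the largest power of two that is at most $n$. By Lemma 7 we find, in time $2^{O(n)}$, a $(K_0,c_0)$-good subset of $\mathbb Z_{B_0}$ of size $\lceil B_0^{x_0}\rceil$ and bias at most $B_0^{-c_0/2}$.

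*Amplification.* We apply Theorem 15 a total of $D+2$ times, with moduli $B_j=B_{j-1}^{k_j}$.

1. Take $k_1=\lfloor2^{(\log B_0)^{1/3}}\rfloor$. Condition (2) holds, because $k_1=n^{o(1)}$ and the bias is polynomially small in $n$. The new bias is at most $n^{-c_1/2}$, and $(\log n)^3\le\log B_1\le n^{o(1)}$.
2. Take $k_2=\lfloor n^a\rfloor$. Then $\log k_2\le(\log B_1)^{1/3}$ and $k_2\,(n^{-c_1/2})^{c_2}\le1$, so (2) holds. Now $\log B_2=n^{a+o(1)}$.
3. In each of the remaining $D$ steps, take $k_j=\lfloor(n/\log B_2)^{1/D}\rfloor$. Since $k_j\le n^{a/4}\le\sqrt{\log B_2}$, condition (2) holds whatever the bias is.

Every $k_j$ tends to infinity with $n$. Every modulus is at most $2^n$, so each step takes time $N^{O_p(1)}$. We end with a $(K_{D+2},c_{D+2})$-good set $T\subset\mathbb Z_B$, where
$$(1-o(1))\,n\le\log B\le n,\qquad |T|=N^{F(x_0)+o(1)}.$$

*Adjusting the size.* Keep each element of $T$ independently with probability $2m/|T|$, and lift it uniformly at random to $\mathbb Z_{2^n}$. Call the result $S$. For each $y\in G_{2^n}$, the sum $\sum_{s\in S}e(sy)$ has mean $2m\hat T(y)$, where $\hat T$ is extended by zero outside $G_B$. By Bernstein's inequality, with high probability all these sums are within $n\sqrt m$ of their means. The method of conditional expectations finds such an outcome in polynomial time.

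For this outcome,
$$m\le|S|\le3m,\qquad |\hat S-\hat T|\le B^{-1/(2p)},\qquad \rho(S)\ge N^{-\xi-o(1)}\rho(T).$$
By Lemma 5 with $\zeta=1/(2p)$, the set $S$ is good, with constants that depend only on $p$.

*The norm estimate.* Define $q$ by $|S|=2^{2n/q}$. Then $q\le p$ and $1/q-1/p=O(1/n)$. By Lemma 3(a), every $S$-polynomial on $G_{2^n}$ satisfies
$$\|f\|_p\le2^{n(1/q-1/p)}\|f\|_q\le C_p\|f\|_2 .$$
Represent the elements of $S$ by integers in $\{1,\dots,2^n\}$. For each real $z$, apply this inequality to $f(z+\cdot)$ on $G_{2^n}$. Averaging its $p$th power over $z\in[0,1]$ gives the inequality of Definition 1. Finally, keep any $m$ elements of $S$. ∎

Placing these sets in dyadic blocks gives an infinite set that separates the $\Lambda(p)$ classes and has maximal density at every scale.

**Corollary 17.** For every $p>2$, the construction yields a $\Lambda(p)$ set $S\subset\mathbb N$ with $|S\cap[1,N]|=\Theta_p(N^{2/p})$, which is not a $\Lambda(q)$ set for any $q>p$. Given the numbers $\lceil2^{2j/p}\rceil$ for $j\le\log N$, its elements up to $N$ can be listed deterministically in time $N^{O_p(1)}$.

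*Proof.* Let $S_j\subset\{1,\dots,2^j\}$ come from Theorem 16, and put $S=\bigcup_{j\ge0}(2^j+S_j)$. Let $f=\sum_jf_j$ be the corresponding decomposition of a polynomial. The Littlewood–Paley inequality and the triangle inequality give
$$\|f\|_p^2\le C\Big\|\sum_j|f_j|^2\Big\|_{p/2}\le C\sum_j\|f_j\|_p^2\le C\,C_p^2\,\|f\|_2^2 .$$
A $\Lambda(q)$ set has only $O(N^{2/q})$ elements up to $N$, so $S$ is not $\Lambda(q)$ for $q>p$. ∎

## 5 Conclusion

Bourgain's theorem for the trigonometric system can be derandomized in polynomial time, for every $p>2$, with optimal size and a constant independent of $N$. Random selection enters only through the existence of one set modulo about $\log N$, which is found by exhaustive search.

Several questions remain. The constant $C_p$ and the exponent of the running time are very large, and we have not tried to optimize them. Our algorithm lists the whole set, and it would be stronger to decide membership in time polynomial in $\log N$. Finally, the proof uses the subgroups and arithmetic progressions of $\mathbb Z_{2^n}$, so it does not select a $\Lambda(p)$ subsystem from an arbitrary bounded orthonormal system.
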